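# The Payne–Pólya–Weinberger problem on the whole sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the best upper bound for the second Dirichlet eigenvalue of an open subset of $\mathbb S^n$ in terms of the first one, for every value of the latter. Below a critical value, no open set attains the bound. Maximizing sequences then homogenize to an explicit potential, unique up to rotation.

## 1. Introduction

This paper is concerned with the following problem: how large can $\lambda_2(\Omega)$ be when $\Omega$ is an open subset of $\mathbb S^n$, $n\ge2$, with $\lambda_1(\Omega)\le\lambda$?

In $\mathbb R^n$ the ball is optimal. This is the Payne–Pólya–Weinberger conjecture, proved by M. S. Ashbaugh and R. D. Benguria [AB1]. The same holds in $\mathbb H^n$ [BL]. On the sphere, the classical result carries a restriction.

**Theorem** ([AB2]). *If a domain $\Omega$ lies in a hemisphere and $B$ is the cap with $\lambda_1(B)=\lambda_1(\Omega)$, then $\lambda_2(\Omega)\le\lambda_2(B)$.*

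Ashbaugh and Benguria ask in [AB2, §1] whether this restriction can be removed. For the related Neumann problem, large caps need not be optimal [BLMN], and the computations of [M] point to homogenization. We show that the restriction cannot be removed, and we find the sharp inequality that holds instead.

Let $r$ be the distance to a pole and $B_a=\{r<a\}$. Let $U_\lambda$ be the radial solution of $\Delta U+\lambda U=0$ with $U_\lambda(0)=1$, and $R=R(\lambda)$ its first zero. We set $\gamma_B=\lambda_2(B_R)-\lambda$. For $\gamma>n$, let $\Theta=\Theta_\gamma$ be the increasing analytic solution of
$$\Theta'^2+(n-1)\frac{\sin^2\Theta}{\sin^2r}=\gamma,\qquad\Theta(0)=0.$$
It reaches $\pi/2$ at a radius $\ell=\ell_\gamma<\pi/2$. We define $w>0$ on $[0,\ell]$ by $w(0)=1$ and
$$(w^2\sin^{n-1}r\,\Theta')'=(n-1)\,w^2\sin^{n-3}r\,\sin\Theta\cos\Theta .$$
We shall see that
$$\mathcal A=\{\lambda>0:\ \gamma_B>n\ \text{ and }\ R+\ell_{\gamma_B}\le\pi\}$$
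is an interval $[\lambda_*,\infty)$ with $0<\lambda_*<n$. For $\lambda<\lambda_*$, the answer is given by the following system in the unknowns $(\gamma,r_0)$, where $\mu=\lambda+\gamma$:
$$\Bigl(\frac{U_\mu''}{U_\mu'}-\frac{U_\lambda'}{U_\lambda}\Bigr)(r_0)=-(\Theta'\cot\Theta)(\pi-r_0),\qquad
\Bigl(\frac{U_\mu'}{U_\mu}-\frac{U_\lambda'}{U_\lambda}\Bigr)(r_0)=(\Theta'\tan\Theta)(\pi-r_0).\tag{1}$$
A solution is *admissible* if $n<\gamma\le n+2\lambda/n$, $\ \pi-\ell_\gamma<r_0<R$, and $U_\mu'<0$ on $(0,r_0]$.

**Theorem 1.1.** *Let $0<\lambda<\lambda_*$. System (1) has a unique admissible solution $(\Gamma(\lambda),r_0)$ with largest $\gamma$. Every open set $\Omega\subset\mathbb S^n$ with $\lambda_1(\Omega)\le\lambda$ satisfies*
$$\lambda_2(\Omega)<\lambda+\Gamma(\lambda),$$
*and this bound is sharp among smooth domains. Moreover $\lambda+\Gamma(\lambda)>\lambda_2(B_R)$.*

Our second result describes the almost extremal sets. Take $\gamma=\Gamma(\lambda)$. Let $u_\lambda$ be the positive continuous function of unit $L^2$ norm that is proportional to $U_\lambda(r)$ for $r\le r_0$ and to $w(\pi-r)$ for $r\ge r_0$. It is the ground state of a Schrödinger operator whose potential vanishes on $B_{r_0}$, has a Dirac layer on $\partial B_{r_0}$, and is at least $\lambda/n$ on the opposite cap.

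**Theorem 1.2.** *Let $0<\lambda<\lambda_*$. Let $\Omega_j$ be open sets with $\lambda_1(\Omega_j)\le\lambda$ and $\lambda_2(\Omega_j)\to\lambda+\Gamma(\lambda)$. After rotations, their normalized ground states converge to $u_\lambda$ in $L^2$. The volume of $\mathbb S^n\setminus\Omega_j$ tends to $0$, and yet every ball contained in $\{r>r_0\}$ meets $\mathbb S^n\setminus\Omega_j$ for large $j$.*

The remaining range is much easier.

**Theorem 1.3.** *If $\lambda\ge\lambda_*$, every open set with $\lambda_1(\Omega)\le\lambda$ satisfies $\lambda_2(\Omega)\le\lambda_2(B_R)$.*

*Remark.* We do not treat the ratio $\lambda_2/\lambda_1$ at fixed volume, which is also discussed in [AB2].

The proofs use $n+1$ test functions. As in [W, AB2], $n$ of them are made orthogonal to the ground state by a choice of pole. Where the extremal potential is positive, the $n+1$ functions form a map into a sphere, as for extremal metrics [Na]. A trial map with one extra component also appears in [SW], for the Neumann problem on $\mathbb S^2$. The main difficulty is that no parameter is left for the last orthogonality condition. We therefore build a one-parameter family of test maps, and prove that none of them gives a larger bound than the extremal one.

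In section 2 we pass to a compact class of subsolutions. In section 3 we treat the case of caps. In section 4 we study the family of test maps, and in section 5 we identify the extremal function. The theorems are deduced in section 6. Some computations are postponed to the appendices.

## 2. A relaxed problem

*From now on $m=n-1$, $t=\cot r$ and $S=1/\sin^2r$. On $(0,R)$ we write $U=U_\lambda$, $p=U'/U<0$, $\varrho=U^2\sin^mr$ and $D=\varrho'/\varrho=2p+mt$.*

### 2.1. Subsolutions

**Definition 2.1.** Let $\mathcal K_\lambda$ be the set of $u\in H^1(\mathbb S^n)$ such that $u\ge0$, $\|u\|_2=1$ and $\Delta u+\lambda u\ge0$ weakly. We set
$$\operatorname{gap}(u)=\inf\Bigl\{\int|\nabla f|^2u^2:\ f\text{ Lipschitz},\ \int fu^2=0,\ \int f^2u^2=1\Bigr\}.$$

If $\lambda_1(\Omega)\le\lambda$, a normalized nonnegative ground state $u$ of $\Omega$, extended by zero, belongs to $\mathcal K_\lambda$. The test functions $fu$ give
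$$\lambda_2(\Omega)-\lambda_1(\Omega)\le\operatorname{gap}(u).\tag{2}$$
For $\lambda\in\mathcal A$, we set $\Gamma(\lambda)=\gamma_B$ and let $u_\lambda$ be the normalized ground state of $B_R$. Sections 3 to 5 prove the following result, together with the solvability of (1) for $\lambda\notin\mathcal A$.

**Theorem 2.2.** *For every $\lambda>0$, the maximum of $\operatorname{gap}$ on $\mathcal K_\lambda$ is $\Gamma(\lambda)$. It is attained exactly at the rotations of $u_\lambda$.*

*Remark 2.3.* If $u\in\mathcal K_\lambda$ vanishes on a band $\{r_1<r<r_2\}$ with $r_1<R$, then it vanishes on $B_{r_1}$. Otherwise its restriction to this cap would have Rayleigh quotient at most $\lambda$. Likewise, it vanishes on $\{r>r_2\}$ if $\pi-r_2<R$.

The next lemma is a form of Picone's identity. It replaces rearrangement.

**Lemma 2.4.** *Let $r_1\le R$, and let $h\in C^{1,1}[0,r_1]$ satisfy $h'(0)=h'(r_1)=0$ and $h\le h(r_1)$. For $u\in\mathcal K_\lambda$,*
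$$\int_{B_{r_1}}\frac{(\varrho h')'}{2\varrho}\,u^2\le-\int_{B_{r_1}}\bigl(h(r_1)-h\bigr)\,|\nabla u-pu\nabla r|^2 .$$

*Proof.* Extend $\eta=h(r_1)-h$ by zero. Then $\eta\in C^{1,1}$ and $\eta p$ is Lipschitz, even if $r_1=R$. Since $p'+p^2+mtp=-\lambda$, integration by parts gives
$$0\ge\int\nabla u\cdot\nabla(\eta u)-\lambda\eta u^2=\int\eta\,|\nabla u-pu\nabla r|^2-\int\bigl(p\eta'+\tfrac12\Delta\eta\bigr)u^2.\qquad\square$$

### 2.2. Choice of the pole

Suppose that $\operatorname{gap}(u)\ge\gamma$, and set $Q(f)=\int(|\nabla f|^2-\gamma f^2)u^2$. This form is nonnegative on functions of mean zero for the weight $u^2$. Hence
$$\text{if }f_1,f_2\text{ have disjoint supports, then }Q(f_1)\ge0\text{ or }Q(f_2)\ge0.\tag{3}$$
For a pole $o$ and a Lipschitz function $G$ on $[0,\pi]$ vanishing at both ends, we set
$$T_o(G)=\int\bigl(G'^2+(mS-\gamma)G^2\bigr)u^2,\qquad r=d(o,\cdot).$$
The degree argument below comes from [AB2, Theorem 2.1], where it is applied to a single profile, symmetric about the equator.

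**Lemma 2.5.** *There is a pole $o$ such that $T_o(G)\ge0$ for every $G$. The same then holds for $-o$.*

*Proof.* Suppose not. As $T_o(G)$ is continuous in $o$, there are finitely many profiles $G_j$ and a continuous partition of unity $(\eta_j)$ such that $T_o(G_j)<0$ whenever $\eta_j(o)>0$. Set
$$H_o(x)=\Bigl(\sum_j\eta_j(o)\,G_j(d(o,x))^2+\eta_j(-o)\,G_j(d(-o,x))^2\Bigr)^{1/2}.$$
This function is radial about $o$, and $H_{-o}=H_o$. By the Cauchy–Schwarz inequality, $T_o(H_o)<0$.

The components of $f_o(x)=H_o(x)\,(x-\langle x,o\rangle o)/\sin r$ are Lipschitz, and $\sum_iQ(f_o^i)=T_o(H_o)$. So $W(o)=\int f_ou^2$ never vanishes. The field $W$ is continuous and tangent, so $W/|W|$ is homotopic to the identity. But $W(-o)=W(o)$, so $W/|W|$ has even degree, a contradiction. $\square$

In what follows the pole is chosen in this way, and we write $T=T_o$.

## 3. Extremal caps

### 3.1. Radial equations

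Our profiles will solve
$$G''+DG'=(mS-\gamma)G,\qquad F''+DF'=-\gamma F.\tag{4}$$
For such a pair,
$$E:=G'^2+(mS-\gamma)G^2+F'^2-\gamma F^2=\frac{(\varrho h')'}{2\varrho},\qquad h=G^2+F^2.\tag{5}$$
The solutions that are regular at $0$ are the multiples of $G=-U_\mu'/U$ and $F=U_\mu/U$, where $\mu=\lambda+\gamma$. For $\gamma=\gamma_B$, the first positive zero of $U_\mu'$ is $R$ [AB2, Lemma 3.1], so $G$ is smooth and positive on $(0,R]$.

Differentiating the equation for $p$ gives
$$p''+Dp'=mSp,\qquad p'(0)=-\lambda/n,\tag{6}$$
so $p'<0$. We also have
$$\bigl(\varrho\,(G'\sin r-G\cos r)\bigr)'=\varrho\,G\,\bigl((n-\gamma)\sin r-2p\cos r\bigr).\tag{7}$$
Integrate (7) over $(0,R)$ with $\gamma=\gamma_B$. If $\lambda\ge n$, then $R\le\pi/2$ and we get $\gamma_B>n$. Thus $[n,\infty)\subset\mathcal A$. If $\lambda<n$, Sturm comparison with the supersolution $(\cos r)^{\lambda/n}$ on $(0,\pi/2)$ gives
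$$-p\cos r<\frac\lambda n\sin r\quad\text{on }(0,R),\qquad\text{hence}\qquad\gamma_B<\gamma^+:=n+\frac{2\lambda}n .\tag{8}$$

Set $c=\Theta'$ and $q=w'/w$. By the definition of $w$, the pair $(\sin\Theta,\cos\Theta)$ solves (4) with $D$ replaced by $\bar D=2q+mt$. For this pair $E=0$. The following lemma is proved in appendix A.

**Lemma 3.1.** *(i) The function $\Theta$ exists, $c>1$ is increasing, $\ell<\pi/2$, and $w$ is smooth with $q\le0$. Both $\Theta$ and $\ell$ depend continuously on $\gamma$. The radius $\ell$ is nonincreasing in $\gamma$ and tends to $\pi/2$ as $\gamma\to n$.*

*(ii) If $\lambda<n$ and $n<\gamma\le\gamma^+$, then on $(0,\ell]$*
$$V:=\lambda+\frac{\Delta w}w\ge\frac\lambda n,\qquad\delta:=q-p>0,\qquad\delta'>0.$$

We set $\Theta^-(r)=\Theta(\min(\pi-r,\ell))$. Note that $mS\le\gamma-c(\ell)^2<\gamma$ on $[\ell,\pi-\ell]$.

### 3.2. Proof of Theorem 2.2 for $\lambda\in\mathcal A$

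Let $\gamma=\gamma_B$, and normalize the regular solution by $G(R)=1$. The function $\varrho G'$ vanishes at $0$ and at $R$, while $mS-\gamma$ changes sign exactly once on $(0,\pi-\ell]$. So $G'>0$ on $(0,R)$, $G'(R)=0$, and $mS<\gamma$ on $[R,\pi-\ell]$. Extend $G$ by $\sin\Theta^-$ on $[R,\pi]$, and let $F=\cos\Theta^-$ on $[0,\pi]$.

Suppose that $u\in\mathcal K_\lambda$ has $\operatorname{gap}(u)\ge\gamma$. By (3), we may assume $Q(F)\ge0$, after exchanging the poles if necessary. Lemma 2.4 gives
$$0\le T(G)+Q(F)\le-\int_{B_R}(1-G^2)|\nabla u-pu\nabla r|^2+\int_{R<r<\pi-\ell}(mS-\gamma)u^2 .$$
So $u=AU$ on $B_R$ for some constant $A$, and $u=0$ on the band.

If $A=0$, then $u=0$ on $B_{\pi-\ell}$, so $Q(F)=0$ for the opposite pole. The same argument applies to that pole, and gives a nonzero constant since $u\ne0$. We may therefore assume $A>0$.

The functions $f_\epsilon=\min(1,(R-r)_+/\epsilon)$ satisfy $\int|\nabla f_\epsilon|^2u^2\to0$. As $\operatorname{gap}(u)>0$, this forces $u=0$ outside $B_R$, that is, $u=u_\lambda$. Finally $\operatorname{gap}(u_\lambda)=\gamma_B$, by (2) and the equality $T(G)=0$ for $u_\lambda$. $\square$

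## 4. A family of radial solutions

*In sections 4 and 5 we assume $\lambda\notin\mathcal A$, so that $\lambda<n$ and $R>\pi/2$. We also assume $n<\gamma\le\gamma^+$.*

For $0<\xi<\ell$, let $(G,F)$ be the $C^1$ pair that equals $(\sin\Theta,\cos\Theta)$ on $[0,\xi]$ and solves (4) on $(\xi,R)$. For $\xi=0$, take the regular solutions with $G'(0)=\sqrt{\gamma/n}$ and $F(0)=1$. The pair depends continuously on $(\gamma,\xi)$ in $C^1_{\rm loc}[0,R)$. This includes $\xi=0$, because the data at $\xi$ agree with those of the regular solutions up to a relative error $O(\xi^2)$.

Let $z$ be the first positive zero of $G$, or $z=R$ if there is none. We set
$$a=\frac{G'}G,\qquad b=\frac{F'}F,\qquad\theta=-\frac{F'}G,\qquad Z=-\frac{GG'}{FF'}.$$
For the pair $(\sin\Theta,\cos\Theta)$, these quantities are $\bar a=c\cot\Theta$, $\bar b=-c\tan\Theta$, $c$ and $1$.

Where $ab<0$, define $\omega>0$, $\varphi\in(0,\pi/2)$ and $C$ by
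$$\omega^2=-ab=\theta^2Z,\qquad\tan^2\varphi=-\frac ba=\frac{G^2}{ZF^2},\qquad C=\gamma-mS\sin^2\varphi .$$
From $a'=mS-\gamma-a^2-Da$ and $b'=-\gamma-b^2-Db$, we obtain
$$\frac{Z'}Z=\frac{a-b}{\omega^2}\,(\omega^2-C),\qquad\varphi'=\operatorname{sgn}(a-b)\,\frac{\omega^2+C}{2\omega}.\tag{9}$$

### 4.1. Comparison with $\Theta$

**Lemma 4.1.**

1. *$G'>0$ on $(0,\ell]$, and $F$ has a first zero $s\in(\xi,\ell)$.*
2. *$GG'+FF'\ge0$ on $[0,s]$.*
3. *$\theta>0$ and $\theta'>0$ on $(\xi,z)$. If $z<R$, then $F'(z)<0$.*
4. *$\theta(\ell)\ge c(\ell)$.*

*Proof.* 1. On $(\xi,\ell)$ we have
$$\bigl(\varrho\,(G'\sin\Theta-G(\sin\Theta)')\bigr)'=2\delta\varrho\,G\,(\sin\Theta)',$$
and the same identity for $F$ and $\cos\Theta$. Both Wronskians vanish at $\xi$. Since $\delta>0$, we get $G\ge\sin\Theta$ and $a>\bar a\ge0$ on $(\xi,\ell]$. Likewise $F$ vanishes before $\ell$, and $b<\bar b<0$ on $(\xi,s)$.

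2. At $\xi$ we have $\varphi=\Theta$ and $Z=1$, as limits if $\xi=0$. At a point of $(\xi,s)$ where $\varphi<\Theta$, (9) gives $\varphi'\ge\sqrt C>c=\Theta'$. Hence $\varphi\ge\Theta$ on $(\xi,s)$, and so $C\le c^2=-\bar a\bar b<\omega^2$. By (9), $Z>1$ there. Since $FF'<0$, the claim follows.

3. The function $k=-F'$ solves $k''+Dk'=(mS-\gamma-2p')k$. Therefore
$$(\varrho G^2\theta')'=-2p'\varrho G^2\theta .\tag{10}$$
Set $\chi=\theta'/\theta=\gamma F/k-D-a$ and $\bar\chi=c'/c\ge0$. Then $\theta(\xi)=c(\xi)$ and $\chi(\xi+)=\bar\chi(\xi)+2\delta(\xi)\ge0$. Since $p'<0$, (10) shows that $\varrho G^2\theta'=\varrho(k'G-kG')$ is positive and increasing on $(\xi,z)$. If $z<R$, this also gives $k(z)>0$.

4. By (10), $\chi'=-2p'-\chi^2-(D+2a)\chi$. The function $\bar\chi$ satisfies the same equation with $q,\bar D,\bar a$. So $X=\chi-\bar\chi$ solves
$$X'+(\chi+\bar\chi+\bar D+2\bar a)X=2\delta'+2\bigl((\bar a+q)-(a+p)\bigr)\chi .$$
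The functions $v=UG$ and $\bar v=w\sin\Theta$ satisfy
$$\bigl(\sin^mr\,(v\bar v'-\bar vv')\bigr)'=Vv\bar v\sin^mr>0,$$
and this Wronskian is nonnegative at $\xi$. Thus $\bar a+q\ge a+p$. As $\delta'>0$ and $X(\xi+)\ge0$, we get $X\ge0$ on $(\xi,\ell]$. It remains to integrate. $\square$

### 4.2. The matching radius

We now also assume $\gamma>\gamma^-:=\max(n,\gamma_B)$. For $\xi=0$, Sturm's theorem gives $z<R$. For $\xi>0$, the value $a(\xi)=\bar a(\xi)$ is smaller than that of the regular solution, by the proof of Lemma 4.1. So $G$ vanishes even earlier, and again $z<R$.

On $[\ell,z]$, the function $\varrho G'$ first decreases and then possibly increases. It starts positive and ends negative, so it has a single zero $\zeta$, which is simple. On $(\zeta,z)$ we have $a<0<b$ and $Z>0$. Moreover $Z(\zeta)=Z(z)=0$ and $Z'(\zeta)>0>Z'(z)$.

**Definition 4.2.** Let $\hat r$ be the first critical point of $Z$ in $(\zeta,z)$. We set
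$$N(\gamma,\xi)=\Theta^-(\hat r)-\varphi(\hat r).$$

**Lemma 4.3.** *The following properties hold on $(\zeta,z)$.*

1. *If $\varphi<\Theta^-$ at some point, then this holds at all later points.*
2. *At a critical point of $Z$ where $\varphi\ge\Theta^-$, we have $Z''<0$.*

*Moreover the sets $\{N>0\}$ and $\{N<0\}$ are open in $(\gamma^-,\gamma^+]\times[0,\ell)$.*

*Proof.* 1. A first later point of equality would lie in $(\pi-\ell,\pi)$. Near it, (9) gives $\varphi'\le-(\gamma-mS\sin^2\varphi)^{1/2}$, while $\Theta^-$ satisfies the corresponding equation. The right-hand side is smooth there, because $c>0$. Gronwall's lemma rules out such a point.

2. At such a point $\omega^2=C$, $\varphi'=-\omega$ and $r>\pi-\ell$. Since $\sin\Theta/\sin r$ is nonincreasing (appendix A), we have $\bar a\le\cot$ on $(0,\ell]$. Hence
$$\omega\cot\varphi\le\bar a(\pi-r)\le-t .$$
It follows that $C'=2mS\sin^2\varphi\,(\omega\cot\varphi+t)\le0$. On the other hand $(\omega^2)'=2\chi\omega^2>0$, because $Z'=0$. As $a-b<0$, (9) gives $Z''<0$.

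By 2, $\hat r$ and $N$ are continuous near any parameter where $N\le0$. So $\{N<0\}$ is open.

Now take a convergent sequence of parameters with $N\le0$. Along a subsequence, the matching radii tend to a critical point $r^*\in(\zeta,z)$ of the limit function $Z$. We have $\varphi(r^*)\ge\Theta^-(r^*)$, and $Z'\ge0$ on $[\zeta,r^*]$. If $\hat r<r^*$, then $Z''(\hat r)=0$, and 2 and 1 give $\varphi(r^*)<\Theta^-(r^*)$, which is false. So $\hat r=r^*$, and $\{N\le0\}$ is closed. $\square$

The next statement is the key monotonicity property.

**Proposition 4.4.** *If $\xi>0$ and $N(\gamma,\xi)=0$, then $\partial_\xi N(\gamma,\xi)>0$. Consequently, if $N(\gamma,0)>0$, then $N(\gamma,\xi)>0$ for all $\xi\in[0,\ell)$.*

*Proof.* By Lemma 4.3, $\hat r$ is locally a smooth function of $\xi$. At $\hat r$ we have $\omega=c(\pi-\hat r)$ and $\varphi'=(\Theta^-)'$. So $\partial_\xi N=-\partial_\xi\varphi$, the last derivative being taken at fixed $r=\hat r$. By Lemma 4.1 and the monotonicity of $c$,
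$$Z(\hat r)=\frac{c(\pi-\hat r)^2}{\theta(\hat r)^2}<\frac{c(\ell)^2}{\theta(\ell)^2}\le1 .$$

The quantities $\varrho G^2\partial_\xi a$ and $\varrho F^2\partial_\xi b$ are Wronskians of solutions of (4), so they do not depend on $r$. At $r=\xi$ we have $\partial_\xi a=-2\delta a$, $\partial_\xi b=-2\delta b$ and $FF'=-GG'$. The two quantities therefore equal $-K$ and $K$, where $K=2(\delta\varrho GG')(\xi)>0$. At $\hat r$, where $GG'<0$, we obtain
$$\partial_\xi\log\tan^2\varphi=\frac K{\varrho FF'}+\frac K{\varrho GG'}=\frac{K\,(1-Z)}{\varrho GG'}<0 .$$

This proves the first claim. If the second failed, the smallest $\xi$ with $N\le0$ would satisfy $N=0$, by Lemma 4.3. Then $N$ would be negative just before it, which is absurd. $\square$

## 5. The extremal function

### 5.1. Test maps

Suppose that $N(\gamma,\xi)\ge0$. We define three nonnegative Lipschitz profiles $G_\xi,F^+_\xi,F^-_\xi$ on $[0,\pi]$.

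- On $[0,\hat r]$: $\ G_\xi=G$, $\ F_\xi^+=\max(F,0)$ and $F^-_\xi=\sqrt{Z(\hat r)}\,\max(-F,0)$.
- On $[\hat r,\pi]$: $\ F^+_\xi=0$ and $(G_\xi,F_\xi^-)=M(\sin\psi,\cos\psi)$, where $\psi=\min(\varphi(\hat r),\Theta^-)$.

Since $\tan^2\varphi=G^2/(ZF^2)$, there is a constant $M>0$ that makes these profiles continuous. The supports of $F^+_\xi$ and $F^-_\xi$ are $[0,s]$ and $[s,\pi]$.

**Proposition 5.1.** *Let $\gamma\in(\gamma^-,\gamma^+]$ be such that $N(\gamma,\cdot)\ge0$. Let $u\in\mathcal K_\lambda$ satisfy $\operatorname{gap}(u)\ge\gamma$. Then there are a pole and a $\xi\in[0,\ell)$ such that $N(\gamma,\xi)=0$, $\ Q(F_\xi^\pm)=0$, and $u$ is a multiple of $U$ on $B_{\hat r}$.*

*Proof.* Choose the pole by Lemma 2.5, and let $F^+_\ell=\cos\Theta(\min(r,\ell))$.

Suppose first that $Q(F_\ell^+)\ge0$ for both poles. Add these two inequalities to $T(\sin\Theta(\min(r,\pi-r,\ell)))\ge0$. We get $\int_{\ell<r<\pi-\ell}(mS-\gamma)u^2\ge0$. So $u$ vanishes on this band, and Remark 2.3 gives $u=0$, which is absurd. We may thus assume $Q(F_\ell^+)<0$.

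For $\xi=0$, Lemma 2.4 with $h=-F^2$ and $r_1=s$ gives $Q(F_0^+)\ge0$. By continuity there is a largest $\xi\in[0,\ell)$ with $Q(F^+_\xi)=0$, and $Q(F^+_{\xi'})<0$ for $\xi'>\xi$. Given $\epsilon>0$, the supports of $(F^-_\xi-\epsilon)_+$ and $F^+_{\xi'}$ are disjoint when $\xi'$ is close to $\xi$. Using (3) and letting $\epsilon\to0$, we get $Q(F_\xi^-)\ge0$.

Let $h=G_\xi^2+(F^+_\xi)^2+(F^-_\xi)^2$ on $[0,\hat r]$. This function is $C^{1,1}$, and it is nondecreasing on $[0,s]$ by Lemma 4.1. On $(s,\hat r)$,
$$h'=2FF'\,\bigl(Z(\hat r)-Z\bigr)>0,$$
and $h'(\hat r)=0$. Identity (5) also holds on $[0,\xi]$, where both sides vanish. Let $r'>\pi-\ell$ be defined by $\Theta^-(r')=\varphi(\hat r)$. Lemma 2.4 yields
$$0\le T(G_\xi)+Q(F^+_\xi)+Q(F^-_\xi)\le-\int_{B_{\hat r}}(h(\hat r)-h)|\nabla u-pu\nabla r|^2+M^2\!\!\int_{\hat r<r<r'}\!\!(mS\sin^2\psi-\gamma)\,u^2 .$$
On $(\hat r,r')$ we have $mS\sin^2\psi\le mS\sin^2\Theta^-<\gamma$. Hence every term above vanishes.

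If $N(\gamma,\xi)>0$, then $r'>\hat r$ and $u$ vanishes on the band $\{\hat r<r<r'\}$. Since $\hat r<R$ and $\pi-r'<R$, Remark 2.3 gives $u=0$. So $N(\gamma,\xi)=0$, and the other claims follow from the vanishing of the remaining terms. $\square$

### 5.2. Solution of the system (1)

Take $\gamma=\gamma^+$ and $\xi=0$. By (7) and (8), $\zeta<\pi/2$. So $\varphi<\pi/2=\Theta^-$ just after $\zeta$, and Lemma 4.3 gives $N(\gamma^+,0)>0$. We define
$$\Gamma=\inf\{\gamma\in(\gamma^-,\gamma^+]:\ N(\cdot,0)>0\text{ on }[\gamma,\gamma^+]\}<\gamma^+ .$$
By Propositions 4.4 and 5.1, no $u\in\mathcal K_\lambda$ has $\operatorname{gap}(u)\ge\gamma$ when $\Gamma<\gamma\le\gamma^+$. Hence
$$\operatorname{gap}\le\Gamma\quad\text{on }\mathcal K_\lambda.\tag{11}$$

**Lemma 5.2.** *We have $\Gamma>\max(n,\gamma_B)$.*

*Proof.* Appendix B provides $u\in\mathcal K_\lambda$ with $\operatorname{gap}(u)>n$. So $\Gamma>n$.

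Suppose that $\Gamma=\gamma_B$. Take $\xi=0$ and let $\gamma\downarrow\gamma_B$, so that $z\to R$. Since $\lambda\notin\mathcal A$, we have $R>\pi-\ell_{\gamma_B}$, and $\tan\Theta^-$ stays bounded near $R$. By Lemma 4.3, $\varphi<\Theta^-$ on $[\hat r,z)$. Also $b=U_\mu'/U_\mu-p\to+\infty$ as $(\gamma,r)\to(\gamma_B,R)$, because $U_\mu(R)\ne0$ in the limit.

If $\hat r\to R$ along a subsequence, then $\tan\varphi(\hat r)=b/\omega\ge b/\sqrt\gamma\to\infty$, a contradiction. Otherwise we pass to the limit and get $b\le|a|\tan^2\Theta^-$ near $R$, for $\gamma=\gamma_B$. This is impossible, since $a$ is then bounded near $R$. $\square$

By Lemma 4.3, $N(\Gamma,0)=0$ and $N(\Gamma,\cdot)\ge0$. By Proposition 4.4,
$$N(\Gamma,\xi)>0\quad\text{for }\xi>0.\tag{12}$$
Let $r_0$ be the matching radius for $(\Gamma,0)$. There $\varphi=\Theta(\pi-r_0)$ and $\omega=c(\pi-r_0)$. Since $a=-\omega\cot\varphi$ and $b=\omega\tan\varphi$, the pair $(\Gamma,r_0)$ is an admissible solution of (1).

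### 5.3. Proof of Theorem 2.2 for $\lambda\notin\mathcal A$

Let $(\gamma,r_0)$ be any admissible solution of (1). Glue $U(r)$ and $w(\pi-r)$ at $r_0$ into a normalized function $u_*$, as in the introduction. Then
$$\Delta u_*+\lambda u_*=\bigl(\beta\,\mathcal H^{n-1}|_{\partial B_{r_0}}+V(\pi-r)\mathbf 1_{r>r_0}\bigr)u_*,\qquad\beta=-q(\pi-r_0)-p(r_0)>0 .$$
So $u_*\in\mathcal K_\lambda$.

By (1), the regular solutions $G,F$ extend to $C^1$ functions $G_*,F_*$ that are proportional to $\sin\Theta^-$ and $\cos\Theta^-$ on $[r_0,\pi]$. They are eigenprofiles of $-u_*^{-2}\operatorname{div}(u_*^2\nabla\,\cdot)$ for the eigenvalue $\gamma$, in angular degrees $1$ and $0$. The first is positive on $(0,\pi)$. The second is strictly decreasing and has one zero, by Lemma 4.1. Sturm's oscillation theorem gives $\operatorname{gap}(u_*)=\gamma$.

By (11), $\Gamma$ is therefore the largest admissible $\gamma$, and it is the maximum of $\operatorname{gap}$ on $\mathcal K_\lambda$. We now take the pair of section 5.2, and write $u_\lambda=u_*$.

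Let $u$ be any maximizer. Proposition 5.1 applies, and $\xi=0$ by (12). So $u=AU$ on $B_{r_0}$, and $A>0$ by Remark 2.3. Choose $\alpha>0$ so that $f=F_0^+-\alpha F_0^-$ has mean zero. Then $Q(f)=0$, so $f$ is a minimizer and
$$\operatorname{div}(u^2\nabla f)=-\Gamma u^2f$$
weakly. Near $\{r=s\}$ the weight is smooth and positive, so $f$ is $C^1$ there. Hence $f=F_*$.

Both $\rho=u^2$ and $\rho=u_\lambda^2$ thus solve $\partial_r(\rho F_*'\sin^mr)=-\Gamma\rho F_*\sin^mr$. As $F_*'<0$ on $(0,\pi)$, the quotient $u^2/u_\lambda^2$ does not depend on $r$. It is constant on $B_{r_0}$, so $u=u_\lambda$. In particular $r_0$ is unique. $\square$

## 6. Proof of the main theorems

### 6.1. The critical value

The function $\Gamma$ is nondecreasing, since $\mathcal K_\lambda$ increases with $\lambda$. Suppose that $\lambda\in\mathcal A$, $\lambda'>\lambda$ and $\lambda'\notin\mathcal A$. Then
$$R(\lambda')>\pi-\ell_{\Gamma(\lambda')}\ge\pi-\ell_{\Gamma(\lambda)}\ge R(\lambda),$$
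which is false. So $\mathcal A$ is a half-line. It contains a neighbourhood of $n$, since $\ell<\pi/2$. Because $\ell_\gamma\to\pi/2$ as $\gamma\to n$, it is closed, and by (8) it contains no small $\lambda$. Thus $\mathcal A=[\lambda_*,\infty)$ with $0<\lambda_*<n$.

Theorem 1.3 now follows from (2) and Theorem 2.2.

### 6.2. Proof of Theorem 1.1

The claims on (1) and the inequality $\Gamma>\gamma_B$ were proved in section 5. By (2) and Theorem 2.2,
$$\lambda_2(\Omega)\le\lambda_1(\Omega)+\Gamma\le\lambda+\Gamma .$$
In case of equality, $\lambda_1(\Omega)=\lambda$ and the ground state is a rotation of $u_\lambda$. This is impossible, because the equation for $u_\lambda$ gives $\int|\nabla u_\lambda|^2<\lambda$.

For sharpness, let $u^\epsilon=e^{\epsilon\Delta}u_\lambda$. The potential $V_\epsilon=\lambda+\Delta u^\epsilon/u^\epsilon$ is smooth and positive. The first two eigenvalues of $-\Delta+V_\epsilon$ are $\lambda$ and $\lambda+\operatorname{gap}(u^\epsilon)$. Since $u^\epsilon\to u_\lambda>0$ uniformly, $\operatorname{gap}(u^\epsilon)\to\Gamma$. Multiply $V_\epsilon$ by a constant slightly less than $1$, so that the first eigenvalue falls below $\lambda$, and apply appendix C. $\square$

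### 6.3. Proof of Theorem 1.2

The set $\mathcal K_\lambda$ is bounded and weakly closed in $H^1$, hence compact in $L^2$. The functional $\operatorname{gap}$ is upper semicontinuous on it, as the infimum of the quotients $\int|\nabla f|^2u^2/\operatorname{Var}_{u^2}(f)$. Its almost maximizers are therefore close to its maximizers; this is the abstract stability lemma of [ABC, §1].

By (2) and Theorem 2.2, $\lambda_1(\Omega_j)\to\lambda$, and the ground states $u_j$ form a maximizing sequence. So $u_j\to u_\lambda$ after rotations. As $\min u_\lambda>0$ and $u_j=0$ outside $\Omega_j$, the volume of the complement tends to $0$. If a ball of $\{r>r_0\}$ were contained in infinitely many $\Omega_j$, we would have $\Delta u_\lambda+\lambda u_\lambda=0$ on it. This contradicts $V>0$. $\square$

## Appendices

### A. Proof of Lemma 3.1

(i) Set $\kappa=\sqrt{\gamma/n}$ and $\sigma=\sin\Theta/\sin r$, so that $c^2+m\sigma^2=\gamma$. The equation reads
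$$\sin r\;\sigma'=\sqrt{\gamma-m\sigma^2}\,\sqrt{1-\sigma^2\sin^2r}-\sigma\cos r,\qquad\sigma(0)=\kappa .$$
The right-hand side vanishes at $(0,\kappa)$, where its $\sigma$-derivative is $-n$. This is not a positive integer, so the Briot–Bouquet theorem [H, Ch. 11] gives a unique analytic solution near $0$. By uniqueness it is even.

If $r>0$ and $\sigma\ge\kappa$, then $\sigma'<0$. As $\sigma(0)=\kappa$, it follows that $\sigma<\kappa<c$ for $r>0$. So $\Theta$ continues until it reaches $\pi/2$, at some $\ell<\pi/(2\kappa)$.

The expression for $\Theta'$ is decreasing in $\Theta$. This gives
$$0\le\Theta_\gamma-\Theta_{\gamma'}\le r\sqrt{\gamma-\gamma'}\qquad(\gamma\ge\gamma'\ge n),$$
where $\Theta_n(r)=r$. The claims on the dependence on $\gamma$ follow.

Set $\tau=\sigma^2/c^2\le1$ and $e=-\sigma'/\sigma=t-\bar a\le t$. We have $\tau(c^2+\bar a^2)=S$, that is,
$$\tau(c^2-1)=(1-\tau)S+\tau e(2t-e).\tag{13}$$
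Differentiation gives
$$\frac{c'}c=m\tau e,\qquad\tau'=-2\tau e(1+m\tau),\qquad e'+m\tau\bar a\,e=\frac{1-\tau}\tau S .$$
Since $e(0)=0$, we get $e>0$ for $r>0$. So $\sigma$ decreases and $c$ increases. The definition of $w$ gives $\bar D=m\tau(t-2e)$, that is,
$$q=-\frac m2P,\qquad P=(1-\tau)t+2\tau e\ge(1+\tau)e\ge0 .$$
The function $P$ is odd and analytic at $0$, so $w$ is smooth.

(ii) Using (13), we compute
$$P'=\sigma^2-\tau-3\tau e^2-2m\tau^2e^2,\qquad tP=\sigma^2-1+\tau e^2 .$$
Since $P^2\ge4\tau e^2$,
$$-\frac2m\frac{\Delta w}w=P'+mtP-\frac m2P^2\le\sigma^2-\tau+m(\sigma^2-1)=\gamma-n-(c^2-1)(1-\tau)\le\frac{2\lambda}n .$$
Hence $V\ge\lambda/n$. Then $\bigl(\sin^mr\,(Uw'-wU')\bigr)'=VUw\sin^mr$ gives $\delta>0$.

Finally, set $Y=\frac m2(\sigma^2-\tau)=\frac m2\tau(c^2-1)$, so that $-q'\le Y$. It suffices to prove $Y<-p'$. This holds at $0$, where $Y=m(\gamma-n)/(2n)<\lambda/n$. Moreover
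$$Y'=m\tau e\,(1+m\tau-c^2)\le m^2\tau e .$$
At a first point where $Y=-p'$, we use (6), the inequality $-p>\frac m2P$, and (13):
$$(-p')'=-p\,(mS+2Y)-mtY>\frac{m^2}2\bigl(PS-t\,\tau(c^2-1)\bigr)\ge\frac{m^2}2\cdot2\tau e\,(S-t^2)=m^2\tau e .$$
So $-p'-Y$ has a positive derivative at its first zero, which is absurd. $\square$

### B. A subsolution with gap larger than $n$

Let $x=\cos r$, and let $u$ be proportional to $\exp(\epsilon x/2)$. For small $\epsilon>0$ we have $u\in\mathcal K_\lambda$. Consider the operators
$$L_j=-\partial_r^2-(mt-\epsilon\sin r)\,\partial_r+mS+(j-1)\,\epsilon x,\qquad j=1,2 .$$
For the weight $u^2$, the eigenprofiles of angular degree $1$ are eigenfunctions of $L_1$, and higher degrees give larger eigenvalues. The derivatives of the nonconstant radial eigenfunctions are eigenfunctions of $L_2$.

For $g=\sin r\,\exp f(x)$ we have
$$\frac{L_jg}g=n+j\epsilon x+(n+2)xf'-(1-x^2)(f''+f'^2+\epsilon f').$$
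With $f'=-\dfrac{j\epsilon}{n+2}+\dfrac{\epsilon^2x}{(n+2)^2}$, this equals
$$n+\frac{\epsilon^2}{(n+2)^2}\Bigl[(n+2)x^2+\bigl(j(n+2-j)-1\bigr)(1-x^2)\Bigr]+O(\epsilon^3).$$
The bracket is at least $2$. By Barta's inequality, the first eigenvalue of $L_j$ is at least $\inf L_jg/g$. So $\operatorname{gap}(u)>n$ for small $\epsilon$.

### C. Perforated spheres

The following result is classical. We recall the argument of D. Cioranescu and F. Murat [CM]; see also [RT].

**Lemma C.1.** *For every smooth $V>0$ on $\mathbb S^n$, there are smooth domains $\Omega_\epsilon$ such that $\lambda_k(\Omega_\epsilon)\to\lambda_k(-\Delta+V)$ for every $k$.*

*Proof.* Take a maximal $4\epsilon$-separated set $(x_i)$, with Voronoi cells $C_i$. Choose $\epsilon_i<\epsilon$ so that the capacity of $B(x_i,\epsilon_i)$ in $B(x_i,\epsilon)$ equals $\int_{C_i}V$. Then $\max_i\epsilon_i/\epsilon\to0$. Let $\Omega_\epsilon$ be the complement of the closed balls $\overline B(x_i,\epsilon_i)$.

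Let $g_\epsilon$ be the continuous function equal to $0$ on these balls, harmonic in the annuli, and equal to $1$ elsewhere. Then $g_\epsilon\rightharpoonup1$ in $H^1$. In $\Omega_\epsilon$ we have $-\Delta g_\epsilon=\nu_\epsilon$, where $\nu_\epsilon$ is uniform on each $\partial B(x_i,\epsilon)$, with mass $\int_{C_i}V$. The trace and Poincaré inequalities on the convex cells $C_i$ give $\|\nu_\epsilon-V\|_{H^{-1}}=O(\epsilon)$.

Let $f_\epsilon\in H^1_0(\Omega_\epsilon)$ converge weakly to $f$, and let $\phi$ be smooth. Then
$$\int\nabla f_\epsilon\cdot\nabla(g_\epsilon\phi)=\int(g_\epsilon\nabla f_\epsilon-f_\epsilon\nabla g_\epsilon)\cdot\nabla\phi+\int f_\epsilon\phi\,d\nu_\epsilon\longrightarrow\int\nabla f\cdot\nabla\phi+Vf\phi .$$
Taking $f_\epsilon=g_\epsilon\phi$ gives $\int|\nabla(g_\epsilon\phi)|^2\to\int|\nabla\phi|^2+V\phi^2$. The Cauchy–Schwarz inequality then gives $\liminf\int|\nabla f_\epsilon|^2\ge\int|\nabla f|^2+Vf^2$ in general. We conclude by Rellich's theorem and the min-max principle. $\square$
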